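\documentclass[10pt,letterpaper]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
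\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{abstract}
Let $X$ be a smooth variety of arbitrary dimension over a perfect field of characteristic $p$. We prove that the de Rham complex of $X$ is the direct sum of its cohomology sheaves as soon as the zeroth one is a direct summand. When $X$ is proper with trivial canonical bundle, it follows that the decomposition is equivalent to Hodge--de Rham degeneration, and that both properties are birational invariants among such varieties. When $X$ is Fano, the decomposition is equivalent to Kodaira--Akizuki--Nakano vanishing. As an application, we decompose the de Rham complex of every smooth complete intersection in a Frobenius split variety, and in particular of every smooth projective hypersurface.
\end{abstract}

\title[Splittings of the de Rham complex]{Splittings of the de Rham complex and a converse to the theorem of Deligne and Illusie}
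\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

Fix a perfect field $k$ of characteristic $p>0$, and let $X$ be a smooth variety of dimension $d$ over $k$, with relative Frobenius $F:X\to X'$. The de Rham complex $K_X=F_*\Omega^\bullet_X$ is linear over $\cO_{X'}$, and by Cartier its cohomology sheaves are the $\Omega^i_{X'}$. We call $X$ \emph{decomposable} if
\[
K_X\cong\bigoplus_i\Omega^i_{X'}[-i]\quad\text{in } D(X').
\]
For proper $X$ this forces the Hodge--de Rham spectral sequence to degenerate, and for projective $X$ it gives Kodaira--Akizuki--Nakano vanishing. This paper concerns the problem of recognizing decomposable varieties when $d>p$.

If $d\le p$, the problem was solved by Deligne and Illusie \cite{DI}: $X$ is decomposable if and only if it lifts to $W_2(k)$. They left open what happens in larger dimension. There, a lifting decomposes the truncations of $K_X$ in $p$ consecutive degrees, by work of Drinfeld and of Bhatt and Lurie \cite{BL1}; see also the paper of Achinger and Suh \cite{AS}. But Petrov \cite{Pe1} found liftable varieties of dimension $p+1$ which are not decomposable, so liftability is not the right condition. Decomposability in all dimensions is known for special classes: abelian varieties \cite{DI}, quadrics in odd characteristic \cite{AS}, and quasi-$F$-split varieties \cite{Pe2}. To our knowledge it has remained open even for smooth hypersurfaces in projective space.

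Our main result says that, in every dimension, decomposability of a proper variety is decided by one cohomology class. We give $\omega_X^p=F^*\omega_{X'}$ its canonical connection, so that $H^n_{\dR}(X,\omega_X^p)=H^n(X',K_X\otimes\omega_{X'})$.

\begin{introthm}\label{thm-A}
Let $X$ be a smooth proper variety of dimension $d$ over $k$. Then $X$ is decomposable if and only if the natural map
\[
k\cong H^d(X',\omega_{X'})\longrightarrow H^d_{\dR}(X,\omega_X^p)
\]
is nonzero. Moreover:
\begin{enumerate}[(i)]
\item If $\omega_X\cong\cO_X$, then $X$ is decomposable if and only if its Hodge--de Rham spectral sequence degenerates at $E_1$.
\item If $\omega_X^{-1}$ is ample, then $X$ is decomposable if and only if it satisfies Kodaira--Akizuki--Nakano vanishing.
\end{enumerate}
\end{introthm}

In case (i) the single equality $\dim H^d_{\dR}(X)=\sum_{i+j=d}h^j(X,\Omega^i_X)$ suffices, see Corollary \ref{cor-CY}. No hypothesis is made on the height of $X$ or on torsion in its crystalline cohomology. The weaker conclusion that such an $X$ lifts to $W_2(k)$ is a known consequence of \cite{DI} and Serre duality, and for $d\le p$ it is equivalent to ours. The new content is in dimension greater than $p$.

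Theorem \ref{thm-A} rests on the following statement, which needs neither properness nor a base field. See Theorem \ref{thm-criterion}.

\begin{introthm}\label{thm-B}
Let $S$ be an $\Fp$-scheme, let $X$ be smooth over $S$, and let $n\ge0$. Then $\tau_{\le n}F_*\Omega^\bullet_{X/S}$ is the direct sum of its shifted cohomology sheaves if and only if the map $\cO_{X'}\to\tau_{\le n}F_*\Omega^\bullet_{X/S}$ has a retraction in $D(X')$.
\end{introthm}

It follows that a smooth variety is decomposable whenever $H^{q+1}(X,\wedge^qT_X)=0$ for $q=1,p,p^2,\dots$ (Corollary \ref{cor-obstruction}). The first of these groups contains the obstruction to lifting modulo $p^2$.

A Frobenius splitting is a retraction of $\cO_{X'}\to F_*\cO_X$. Theorem \ref{thm-B} shows that decomposability is a condition of the same shape, and a retraction is much easier to transport or to construct than a full decomposition. We give two applications. The first does not use resolution of singularities, see Theorem \ref{thm-birational}.

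\begin{introthm}\label{thm-C}
Let $X$ and $Y$ be $K$-equivalent smooth proper varieties over $k$. Then $X$ is decomposable if and only if $Y$ is. In particular, Hodge--de Rham degeneration is a birational invariant among smooth proper varieties with trivial canonical bundle.
\end{introthm}

The second settles the case of hypersurfaces, see \S\ref{sub-zero}.

\begin{introthm}\label{thm-D}
Let $P$ be a variety over $k$, let $E$ be a vector bundle on $P$, and let $X\subset P$ be the zero scheme of a regular section of $E$. Suppose that $X$ is smooth and that one of the following holds:
\begin{enumerate}[(a)]
\item $P$ is Frobenius split and $E$ is a direct sum of line bundles;
\item $P$ is smooth and the total space of $E^\vee$ is Frobenius split.
\end{enumerate}
Then $X$ is decomposable. In particular, every smooth complete intersection in projective space is decomposable, whatever its dimension and multidegree.
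\end{introthm}

The line bundles in (a) need not be ample, and $X$ itself may be of general type. Part (b) applies to determinantal loci (Example \ref{ex-determinantal}).

We now describe the proof of Theorem \ref{thm-B} and its debts. The closest earlier work is \cite{Pe2}. Petrov observes that $K_X$ decomposes after pullback along Frobenius, because the de Rham stack of $X$ is a gerbe over $X'$ which $X$ trivializes. He then descends the decomposition using a Frobenius splitting. We follow the same pattern, but use that a gerbe is trivialized by pullback to itself. In terms of complexes, $K_X$ decomposes after tensoring with $K_X$, and a retraction of $\cO_{X'}\to K_X$ removes the extra factor. This choice is what makes the resulting condition necessary as well as sufficient. We avoid stacks by working with an explicit complex built from the $p$-curvature on the divided power envelope of the diagonal. It is a variant of the double complexes by which Ogus and Vologodsky \cite{OV} compare de Rham and Higgs cohomology.

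The paper is organized as follows. In \S\ref{sec-prelim} we collect standard facts on the de Rham complex and on divided powers. In \S\ref{sec-square} we study the tensor square of the de Rham complex and prove Theorem \ref{thm-B}. Theorems \ref{thm-A} and \ref{thm-C} are proved in \S\ref{sec-proper}, and Theorem \ref{thm-D} in \S\ref{sec-thick}.

\subsection{Notation}
\begin{itemize}[leftmargin=*]
\item A variety is a separated, geometrically integral $k$-scheme of finite type.
\item For a scheme $X$ over an $\Fp$-scheme $S$, we write $X'$ for its base change along the Frobenius of $S$. We identify the topological spaces of $X$ and $X'$ and often omit $F_*$. For $f\in\cO_X$ we write $f'$ for its pullback to $X'$, so that $F^*f'=f^p$.
\item $D(X')$ is the derived category of $\cO_{X'}$-modules. Tensor products of differential graded algebras follow the Koszul sign rule.
\item A $k$-scheme $P$ is Frobenius split if $\cO_{P'}\to F_*\cO_P$ has an $\cO_{P'}$-linear retraction.
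\item A section of a vector bundle is regular if its local components form a regular sequence at every point of its zero scheme.
\item $A\langle y_1,\dots,y_c\rangle$ is the divided power polynomial algebra over $A$, with basis $y^{[m]}$, $m\in\mathbb N^c$. For an ideal $I$ in an $\Fp$-algebra, $I^{[p]}$ is the ideal generated by the $p$th powers of the elements of $I$.
\end{itemize}

\section{Preliminaries}\label{sec-prelim}

\subsection{The de Rham complex}
We fix the meaning of decomposability and recall its standard consequences. Let $X\to S$ be smooth, with $S$ an $\Fp$-scheme. Working on one open and closed piece at a time, we assume that the relative dimension $d$ is constant. Put
\[
K=K_X=F_*\Omega^\bullet_{X/S},\qquad K_n=\tau_{\le n}K,
\]
and write $\Omega^i_{X'}$ for $\Omega^i_{X'/S}$. Then $K$ is a commutative differential graded $\cO_{X'}$-algebra with finite locally free terms. The Cartier isomorphism \cite[Thm.~7.2]{Katz} is the isomorphism of graded $\cO_{X'}$-algebras
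\[
C^{-1}:\bigoplus_i\Omega^i_{X'}\xrightarrow{\sim}\cH^*(K),\qquad df'\mapsto[f^{p-1}df].
\]

\begin{lemma}\label{lem-kunneth}
For $A\in D(X')$, the K\"unneth map $\cH^*(A)\otimes\cH^*(K)\to\cH^*(A\otimes K)$ is an isomorphism, functorial in $A$.
\end{lemma}
\begin{proof}
The complex $K$ is bounded, and its terms and cohomology sheaves are locally free. By descending induction on the degree, its cycles and boundaries are locally direct summands. So $K$ is locally the direct sum of its cohomology and a contractible complex.
\end{proof}

\begin{Def}
A \emph{section in degree $i$} is a morphism $s_i:\Omega^i_{X'}[-i]\to K$ in $D(X')$ which induces $C^{-1}$ on $\cH^i$. We say that $K_n$ is \emph{decomposable} if there are sections in all degrees $i\le n$, and that $X$ is \emph{decomposable} if $K_d=K$ is.
\end{Def}

Sections in degrees $i\le n$ factor through $K_n$ and add up to an isomorphism $\bigoplus_{i\le n}\Omega^i_{X'}[-i]\cong K_n$. Conversely, any such isomorphism yields sections after composing with automorphisms of the $\Omega^i_{X'}$. So the definition agrees with that of the introduction.

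Now let $S=\Spec k$. For a vector bundle $M$ on $X'$, the complex $K\otimes M$ is the de Rham complex of $F^*M$ with its canonical connection. Its canonical filtration gives the conjugate spectral sequence
\begin{equation}\label{eq-conj}
E_2^{j,i}=H^j(X',\Omega^i_{X'}\otimes M)\Longrightarrow H^{i+j}_{\dR}(X,F^*M).
\end{equation}
We say that a smooth projective variety of dimension $d$ satisfies \emph{Kodaira--Akizuki--Nakano vanishing} if $H^j(X,\Omega^i_X\otimes L^{-1})=0$ for all ample $L$ and all $i+j<d$. The next lemma is the argument of Deligne, Illusie and Raynaud \cite[\S2]{DI}.

\begin{lemma}\label{lem-consequences}
Let $X$ be smooth, proper and decomposable over $k$. Then its Hodge--de Rham spectral sequence degenerates at $E_1$. If $X$ is a projective variety, it satisfies Kodaira--Akizuki--Nakano vanishing.
\end{lemma}
\begin{proof}
For any line bundle $L$ on $X$, the decomposition and the Hodge filtration give
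\[
\sum_{i+j=n}h^j(X,\Omega^i_X\otimes L^{-1})=\dim H^n_{\dR}(X,L^{-p})\le\sum_{i+j=n}h^j(X,\Omega^i_X\otimes L^{-p}).
\]
For $L=\cO_X$ the equality is the degeneration. For $L$ ample and $n<d$, iterate the inequality. The right side vanishes once $L$ is replaced by a large power, by Serre duality and Serre vanishing.
\end{proof}

\subsection{Recollections on divided powers}
We use two descriptions of divided power envelopes. First, let $Y\to T$ be smooth with a section, where $T$ is an $\Fp$-scheme, and let $\xi_1,\dots,\xi_d$ be relative \'etale coordinates vanishing on the section. Then the envelope of the section is $\cO_T\langle\xi_1,\dots,\xi_d\rangle$ \cite[Prop.~3.32]{BO}. Its relative de Rham complex is a resolution of $\cO_T$, because $d\xi^{[m]}=\xi^{[m-1]}d\xi$.

The second description is also well known. We include the short proof.

\begin{lemma}\label{lem-envelope}
Let $f_1,\dots,f_c$ be a regular sequence in an $\Fp$-algebra $A$, generating the ideal $I$. The divided power envelope of $I$ is
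\[
A\langle y_1,\dots,y_c\rangle/(y_1-f_1,\dots,y_c-f_c)=\bigoplus_{m\in\mathbb N^c}(A/I^{[p]})\,y^{[pm]}.
\]
\end{lemma}
\begin{proof}
Call the left side $R$. By the construction in \cite[Thm.~3.19]{BO}, the envelope is the quotient of the divided power algebra $\Gamma_A(I)$ by the elements $f^{[1]}-f$, $f\in I$. The relations among the $f_i$ are generated by the Koszul relations. Hence the envelope is the quotient of $R$ by the images of the elements $(f_jy_i-f_iy_j)^{[n]}$, $n\ge1$. Such an image equals
\[
\sum_{a+b=n}(-1)^b\,y_j^a\,y_i^b\,y_i^{[a]}\,y_j^{[b]}.
\]
This expression vanishes already in $\mathbb Z\langle y\rangle\subset\mathbb Q[y]$, where it is $(y_iy_j)^n(1-1)^n/n!$. So the envelope is $R$. The direct sum decomposition holds because $\Fp\langle y\rangle$ is free over $\Fp[y]/(y_1^p,\dots,y_c^p)$ on the $y^{[pm]}$.
\end{proof}

\section{The tensor square of the de Rham complex}\label{sec-square}

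In this section $S$ is any $\Fp$-scheme, $X\to S$ is smooth of relative dimension $d$, and unadorned tensor products are over $\cO_{X'}$. In \S\ref{sub-theta} we construct a canonical morphism from
\[
\Lambda=\bigoplus_i\Omega^i_{X'}[-i],
\]
viewed as a differential graded algebra with zero differential, to $K\otimes K$. In \S\ref{sub-criterion} we deduce Theorem \ref{thm-B}.

\subsection{A canonical morphism}\label{sub-theta}
By Lemma \ref{lem-kunneth} we may identify the graded algebras $\cH^*(K\otimes K)$ and $\cH^*(K)\otimes\cH^*(K)$.

\begin{prop}\label{prop-theta}
There is a morphism $\theta:\Lambda\to K\otimes K$ in $D(X')$ such that $\cH^*(\theta)$ is the homomorphism of graded $\cO_{X'}$-algebras given on $\eta\in\Omega^1_{X'}$ by
\begin{equation}\label{eq-theta}
\eta\longmapsto 1\otimes C^{-1}(\eta)-C^{-1}(\eta)\otimes1.
\end{equation}
\end{prop}

We will construct a differential graded algebra $\cT$ which receives maps from both $\Lambda$ and $K\otimes K$. Let $\cQ=\cO_X\otimes\cO_X$ be the degree zero part of $K\otimes K$, and let $\cP$ be the divided power envelope of the diagonal in $X\times_SX$. Sections of a divided power ideal have zero $p$th power, so the two maps $\cO_X\to\cP$ agree on $\cO_{X'}$. Thus $\cP$ is a $\cQ$-algebra.

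Locally, choose \'etale coordinates $x_1,\dots,x_d$ on $X$ and put $\xi_i=1\otimes x_i-x_i\otimes1$. Regarding both rings as algebras over the first copy of $\cO_X$, we have
\[
\cQ=\cO_X[\xi_1,\dots,\xi_d]/(\xi_1^p,\dots,\xi_d^p)\ \subset\ \cP=\cO_X\langle\xi_1,\dots,\xi_d\rangle.
\]
The de Rham complex of the envelope is
\[
\cP\otimes_{\cO_{X\times_SX}}\Omega^\bullet_{X\times_SX/S}=\cP\otimes_{\cQ}(K\otimes K),
\]
and we denote its $\cO_{X'}$-linear differential by $\nabla$.

The component of $\nabla$ along the second factor is an integrable connection on $\cP$, viewed as a module over the second copy of $\cO_X$. Let
\[
\psi:\cP\to\cP\otimes_{\cO_X}F^*\Omega^1_{X'}=\cP\otimes\Omega^1_{X'}
\]
be its $p$-curvature \cite[\S5]{Katz}. The vector field $\partial/\partial x_i$ acts through this connection by the derivation $\partial_i$ which kills the first copy of $\cO_X$ and sends $\xi^{[m]}$ to $\xi^{[m-e_i]}$. As $(\partial/\partial x_i)^p=0$ on $\cO_X$, we get
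\[
\psi(a)=\sum_i\partial_i^p(a)\otimes dx_i'.
\]
Each $\partial_i^p$ is a derivation which kills $\cQ$. Therefore $\psi$ extends uniquely to a graded derivation $\Psi$ of degree one of the graded algebra
\[
\cT=\cP\otimes_{\cQ}(K\otimes K)\otimes\Lambda
\]
which kills $K\otimes K$ and $\Lambda$. We also extend $\nabla$ to a graded derivation of $\cT$ which kills $\Lambda$. None of these definitions depends on the coordinates.

\begin{lemma}\label{lem-T}
We have $(\nabla+\Psi)^2=0$. For this differential, the natural maps
\[
\alpha:K\otimes K\to\cT,\qquad\beta:\Lambda\to\cT
\]
are maps of differential graded $\cO_{X'}$-algebras, and $\alpha$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
The assertions are local, so we use coordinates. Consider the following differential graded $\Fp$-algebras in one variable. Let $B$ be the de Rham complex of $\Fp\langle\xi\rangle$, and let $B_0\subset B$ be the subalgebra generated by $\xi$ and $d\xi$. The operator $\partial^p:\xi^{[m]}\mapsto\xi^{[m-p]}$, acting on coefficients, is a derivation of $B$ which commutes with the differential. It gives an exact sequence of complexes
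\begin{equation}\label{eq-B}
0\to B_0\to B\xrightarrow{\ \partial^p\ }B\to0.
\end{equation}
Let $B_1=B\oplus\varepsilon B$, where $\varepsilon$ is a closed element of degree one with $\varepsilon^2=0$, and where the differential on $B$ is $b\mapsto db+\varepsilon\,\partial^p(b)$. This is the total complex of $\partial^p:B\to B$. By \eqref{eq-B}, the inclusion $B_0\to B_1$ is a quasi-isomorphism.

The forms $dx_i\otimes1$ and $d\xi_i$ are a $\cQ$-basis of the degree one part of $K\otimes K$. Let the $i$th copy of $(\xi,\varepsilon)$ stand for $(\xi_i,dx_i')$, with $dx_i'\in\Lambda$. Then
\[
K\otimes K=K\otimes_{\Fp}B_0^{\otimes d},\qquad \cT=K\otimes_{\Fp}B_1^{\otimes d},
\]
where the tensor powers are over $\Fp$ and $K$ is the first factor. Under these identifications $\nabla+\Psi$ is the tensor product differential, and $\alpha$ is induced by $B_0\to B_1$. All assertions follow.
\end{proof}

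\begin{proof}[Proof of Proposition \ref{prop-theta}]
Put $\theta=\alpha^{-1}\circ\beta$. Then $\cH^*(\theta)$ is a homomorphism of $\cO_{X'}$-algebras, so it is enough to check \eqref{eq-theta} locally for $\eta=dx_i'$. Write $x=x_i\otimes1$, $\xi=\xi_i$ and $y=1\otimes x_i=x+\xi$. Since $(p-1)!=-1$ in $\Fp$,
\[
(\nabla+\Psi)(\xi^{[p]})=\xi^{[p-1]}d\xi+\beta(dx_i')=\beta(dx_i')-\alpha(\xi^{p-1}d\xi).
\]
Hence $\cH^1(\theta)(dx_i')=[\xi^{p-1}d\xi]$. The polynomial $h=((x+\xi)^p-x^p-\xi^p)/p$ has integer coefficients, and in $K\otimes K$ we have
\[
dh=y^{p-1}dy-x^{p-1}dx-\xi^{p-1}d\xi.
\]
So $[\xi^{p-1}d\xi]=[y^{p-1}dy]-[x^{p-1}dx]$, which is \eqref{eq-theta}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-B}}\label{sub-criterion}

\begin{thm}\label{thm-criterion}
Let $n\ge0$. Then $K_n$ is decomposable if and only if the unit $\cO_{X'}\to K_n$ has a retraction in $D(X')$.
\end{thm}
\begin{proof}
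A decomposition gives a retraction by projecting to degree zero. Conversely, let $r:K_n\to\cO_{X'}$ be a retraction, and let $i\le n$. By Lemma \ref{lem-kunneth}, the map $K_n\otimes K\to K\otimes K$ is an isomorphism on cohomology sheaves in degrees at most $n$. The restriction of $\theta$ to $\Omega^i_{X'}[-i]$ factors through
\[
\tau_{\le n}(K\otimes K)\cong\tau_{\le n}(K_n\otimes K),
\]
so it lifts to a morphism $\theta_i:\Omega^i_{X'}[-i]\to K_n\otimes K$. Define
\[
s_i=(r\otimes\id)\circ\theta_i:\Omega^i_{X'}[-i]\longrightarrow K.
\]

We compute $\cH^i(s_i)$. Let $e:\cH^*(K)\to\cO_{X'}$ be the projection to degree zero. Since the target of $r$ lies in degree zero, $\cH^*(r)$ is the restriction of $e$ to $\cH^*(K_n)$. By the functoriality in Lemma \ref{lem-kunneth},
\[
\cH^i(s_i)=(e\otimes\id)\circ\cH^i(\theta).
\]
Both $e\otimes\id$ and $\cH^*(\theta)$ are algebra homomorphisms. By \eqref{eq-theta} their composite equals $C^{-1}$ in degree one, hence in all degrees. Thus $s_i$ is a section in degree $i$.
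\end{proof}

There is a dual formulation. Write $\omega_{X'}=\Omega^d_{X'}$, and let $c_X:K\to\omega_{X'}[-d]$ be the projection to the top cohomology sheaf, that is, the Cartier operator on $d$-forms.

\begin{cor}\label{cor-top}
If there is a section in degree $d$, then $X$ is decomposable.
\end{cor}
\begin{proof}
Given $s_d$, form the composite
\[
K\otimes\omega_{X'}[-d]\xrightarrow{\id\otimes s_d}K\otimes K\longrightarrow K\xrightarrow{c_X}\omega_{X'}[-d],
\]
whose middle map is multiplication. After tensoring with $\omega_{X'}^{-1}[d]$, it becomes a retraction of the unit.
\end{proof}

For the rest of the paper we take $S=\Spec k$. The next proof uses the multiplicative structure in the manner of \cite{DI}.

\begin{cor}\label{cor-obstruction}
Let $X$ be a smooth variety of dimension $d$. Suppose $H^{q+1}(X,\wedge^qT_X)=0$ for every $q=p^m<d$ with $m\ge0$. Then $X$ is decomposable.
\end{cor}
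\begin{proof}
For $q\ge d$ the group vanishes for reasons of dimension. We show by induction on $n$ that $K_n$ is decomposable, the case $n=0$ being clear.

Suppose $n$ is not of the form $p^m$. If $a$ is the largest power of $p$ dividing $n$, then $0<a<n$ and $p\nmid\binom na$. The composite of comultiplication and multiplication $\Omega^n_{X'}\to\Omega^a_{X'}\otimes\Omega^{n-a}_{X'}\to\Omega^n_{X'}$ is $\binom na$, so the multiplication has a right inverse. Composing it with the product of $s_a$ and $s_{n-a}$ in $K$ gives a section in degree $n$.

Suppose $n=p^m$. The obstruction to extending a retraction $K_{n-1}\to\cO_{X'}$ to $K_n$ lies in $\Ext^{n+1}(\Omega^n_{X'},\cO_{X'})=H^{n+1}(X',\wedge^nT_{X'})=0$. So Theorem \ref{thm-criterion} applies.
\end{proof}

\begin{cor}\label{cor-image}
Let $g:X\to Y$ be a morphism of smooth varieties such that $\cO_Y\to Rg_*\cO_X$ has a retraction. If $X$ is decomposable, then so is $Y$.
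\end{cor}
\begin{proof}
The composite $K_Y\to Rg'_*K_X\to Rg'_*\cO_{X'}\to\cO_{Y'}$ is a retraction of the unit.
\end{proof}

\section{Proper varieties}\label{sec-proper}

On a proper variety, Serre duality turns the existence of a retraction into a statement about cohomology groups. We use this to prove Theorem \ref{thm-A} in \S\ref{sub-converse} and Theorem \ref{thm-C} in \S\ref{sub-birational}. Throughout, $X$ is a smooth proper variety of dimension $d$.

\subsection{Proof of Theorem \ref{thm-A}}\label{sub-converse}
Let $\iota_X:H^d(X',\omega_{X'})\to H^d(X',K\otimes\omega_{X'})$ be the map induced by the unit. By \eqref{eq-conj}, for every $n$ we have
\begin{equation}\label{eq-ineq}
\dim H^n_{\dR}(X,\omega_X^p)\le\sum_{i+j=n}h^j(X,\Omega^i_X\otimes\omega_X).
\end{equation}

\begin{thm}\label{thm-class}
The following are equivalent:
\begin{enumerate}[(i)]
\item $X$ is decomposable;
\item equality holds in \eqref{eq-ineq} for every $n$;
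\item equality holds in \eqref{eq-ineq} for $n=d-1$ or for $n=d$;
\item $\iota_X\ne0$.
\end{enumerate}
\end{thm}
\begin{proof}
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are clear. Consider \eqref{eq-conj} with $M=\omega_{X'}$. Its term $E_2^{d,0}$ is one-dimensional, and $E_\infty^{d,0}$ is the image of $\iota_X$. Equality in \eqref{eq-ineq} means that all differentials entering or leaving total degree $n$ vanish. So under (iii) no differential hits $E_2^{d,0}$, and (iv) holds.

Serre duality for perfect complexes identifies the dual of $\iota_X$ with the restriction map
\[
\Hom_{D(X')}(K,\cO_{X'})\longrightarrow\Hom(\cO_{X'},\cO_{X'})=k.
\]
Under (iv) this map is surjective, so the unit has a retraction. Theorem \ref{thm-criterion} gives (i).
\end{proof}

The two remaining assertions of Theorem \ref{thm-A} are contained in the following corollaries.

\begin{cor}\label{cor-CY}
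Suppose $\omega_X\cong\cO_X$. The following are equivalent:
\begin{enumerate}[(i)]
\item $X$ is decomposable;
\item the Hodge--de Rham spectral sequence of $X$ degenerates at $E_1$;
\item $\dim H^d_{\dR}(X)=\sum_{i+j=d}h^j(X,\Omega^i_X)$;
\item the map $H^d(X',\cO_{X'})\to H^d_{\dR}(X)$ is nonzero.
\end{enumerate}
When they hold, the Hodge--de Rham spectral sequence of every finite \'etale cover of $X$ degenerates. If moreover $X$ is projective, it satisfies Kodaira--Akizuki--Nakano vanishing.
\end{cor}
\begin{proof}
A trivialization of $\omega_{X'}$ identifies the four conditions with those of Theorem \ref{thm-class}. For an \'etale map $Y\to X$, the complex $K_Y$ is the pullback of $K_X$. So the last two statements follow from Lemma \ref{lem-consequences}.
\end{proof}

\begin{cor}\label{cor-Fano}
Suppose $\omega_X^{-1}$ is ample. The following are equivalent:
\begin{enumerate}[(i)]
\item $X$ is decomposable;
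\item $X$ satisfies Kodaira--Akizuki--Nakano vanishing;
\item $H^{d-q-1}(X,\Omega^q_X\otimes\omega_X)=0$ for every $q=p^m<d$ with $m\ge0$.
\end{enumerate}
\end{cor}
\begin{proof}
Lemma \ref{lem-consequences} gives (i)$\Rightarrow$(ii), and (iii) is a special case of (ii). The groups in (iii) are Serre dual to those in Corollary \ref{cor-obstruction}, so (iii) implies (i).
\end{proof}

\begin{rmk}
For general $X$, the twist by $\omega_X$ in Theorem \ref{thm-class} cannot be dropped. Achinger and Zdanowicz \cite{AZ} construct a blow-up of $\mathbb P^3$ in points and lines which does not lift to $W_2(k)$. It is therefore not decomposable \cite[\S3]{DI}, although its Hodge--de Rham spectral sequence degenerates.
\end{rmk}

\subsection{Birational invariance}\label{sub-birational}
Let $\varphi:X\dashrightarrow Y$ be a dominant rational map of degree $m$ prime to $p$ between smooth proper varieties of dimension $d$. Let $Z$ be the normalization of the closure of its graph, with projections $f:Z\to X$ and $g:Z\to Y$. Since $\varphi$ is separable, $f^*\omega_X$ and $g^*\omega_Y$ are subsheaves of the sheaf of rational $d$-forms on $Z$. Recall that $X$ and $Y$ are \emph{$K$-equivalent} if these subsheaves coincide for some birational $\varphi$.

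As in the work of Chatzistamatiou and R\"ulling \cite{CR}, we use Grothendieck duality on the singular correspondence $Z$ in place of a resolution.

\begin{thm}\label{thm-birational}
Suppose that $g^*\omega_Y\subset f^*\omega_X$. If $X$ is decomposable, then so is $Y$.
\end{thm}
\begin{proof}
Let $K_Z=F_*(\Omega^\bullet_Z/\Omega^{>d}_Z)$, a differential graded $\cO_{Z'}$-algebra. Pullback of forms gives unital maps $f'^*K_X\to K_Z$ and $g'^*K_Y\to K_Z$. As $Z'$ is normal, its dualizing sheaf $\omega_{Z'}$ is the pushforward of the sheaf of $d$-forms on the smooth locus. Restricting to that locus and applying the Cartier operator defines a map of complexes
\[
c_Z:K_Z\to\omega_{Z'}[-d].
\]

Choose a section $s_d$ in degree $d$ for $X$, and let $s$ be the composite
\[
g'^*\omega_{Y'}[-d]\longrightarrow f'^*\omega_{X'}[-d]\xrightarrow{Lf'^*s_d}f'^*K_X\longrightarrow K_Z.
\]
Then $c_Z\circ s$ is the shift of a map of sheaves $g'^*\omega_{Y'}\to\omega_{Z'}$. Over the open set where $f$ is an isomorphism this map is pullback of forms, because $c_X\circ s_d=\id$. Since $\omega_{Z'}$ is torsion-free, it is pullback of forms everywhere.

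Now consider the composite
\[
g'^*K_Y\otimes g'^*\omega_{Y'}[-d]\longrightarrow K_Z\otimes^LK_Z\longrightarrow K_Z\xrightarrow{c_Z}\omega_{Z'}[-d],
\]
where the first map uses $s$ on the second factor and the second map is multiplication. Its restriction along the unit of $K_Y$ is $c_Z\circ s$. Taking cohomology, we find that the pullback map
\begin{equation}\label{eq-pullback}
H^d(Y',\omega_{Y'})\longrightarrow H^d(Z',\omega_{Z'})
\end{equation}
factors through $\iota_Y$.

It remains to see that \eqref{eq-pullback} is injective. The sheaf $\omega_{Z'}$ is the lowest cohomology sheaf of the dualizing complex of $Z'$, so Grothendieck duality \cite{RD} provides a trace $Rg'_*\omega_{Z'}\to\omega_{Y'}$. Its composite with the pullback $\omega_{Y'}\to Rg'_*\omega_{Z'}$ is an endomorphism of the line bundle $\omega_{Y'}$. This endomorphism is multiplication by $m$ on the dense open set over which $g'$ is finite \'etale, hence everywhere. As $p\nmid m$, the map \eqref{eq-pullback} is injective. So $\iota_Y\neq0$, and Theorem \ref{thm-class} applies.
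\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-C}]
For the first statement, apply Theorem \ref{thm-birational} to $\varphi$ and to $\varphi^{-1}$. Suppose next that $X$ and $Y$ are birational with trivial canonical bundles. The pullback of a generator of $\omega_Y$ is a nonzero $d$-form on $X$ which is regular outside codimension two, hence regular. Since $H^0(X,\cO_X)=k$, it generates $\omega_X$. Thus $X$ and $Y$ are $K$-equivalent, and we conclude by Corollary \ref{cor-CY}.
\end{proof}

\section{Divided power thickenings and zero loci}\label{sec-thick}

In \S\ref{sub-pd} we show that a splitting of Frobenius on any divided power thickening of $X$ yields a retraction of the unit of $K_X$. In \S\ref{sub-zero} we construct such splittings for zero loci.

\subsection{A criterion}\label{sub-pd}
Let $X$ be smooth over $k$, and let $X\hookrightarrow T$ be a closed immersion of $k$-schemes whose ideal $J$ carries divided powers. Sections of $J$ have zero $p$th power. So $T$ has the same topological space as $X$, and there is a $k$-algebra homomorphism
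\begin{equation}\label{eq-frobT}
\cO_{X'}\to\cO_T,\qquad f'\mapsto\tilde f^{\,p},
\end{equation}
where $\tilde f$ is any local lift of $f$.

\begin{prop}\label{prop-pd}
If \eqref{eq-frobT} has an $\cO_{X'}$-linear retraction, then $X$ is decomposable.
\end{prop}
\begin{proof}
By Theorem \ref{thm-criterion} it suffices to factor \eqref{eq-frobT} through the unit of $K$ in $D(X')$. The factorization is given by evaluating crystalline cohomology on $T$. We spell it out in order to see the linearity.

Let $\cD$ be the divided power envelope of $X$ in $T\times_kX$, compatible with the divided powers on $J$. Locally, choose \'etale coordinates $x_i$ on $X$ and lifts $\tilde x_i\in\cO_T$. Since $J$ is a nil ideal, they determine a retraction $T\to X$, that is, a section of $T\times_kX\to T$. Then $\cD$ is the envelope of this section \cite[Rmk.~3.20]{BO}, so $\cD=\cO_T\langle x_1-\tilde x_1,\dots,x_d-\tilde x_d\rangle$. Hence in the diagram
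\[
\Omega^\bullet_X\longrightarrow\cD\otimes_{\cO_X}\Omega^\bullet_X\longleftarrow\cO_T
\]
the right map is a quasi-isomorphism. For $f\in\cO_X$ with lift $\tilde f\in\cO_T$, the difference $f-\tilde f$ lies in the divided power ideal of $\cD$, so $f^p=\tilde f^{\,p}$ in $\cD$. Thus both maps are maps of differential graded $\cO_{X'}$-algebras, and they give the required factorization.
\end{proof}

For $T=X$ we recover the theorem of Petrov \cite{Pe2} that smooth Frobenius split varieties are decomposable.

\subsection{Proof of Theorem \ref{thm-D}}\label{sub-zero}
Let $c$ be the rank of $E$, let $I\subset\cO_P$ be the ideal of $X$, and let $T$ be the divided power envelope of $X$ in $P$. We construct a retraction of \eqref{eq-frobT}. For a line bundle $M$ on $P$ we will use the identification
\begin{equation}\label{eq-bracket}
F_*(M/I^{[p]}M)=F_*M\otimes_{\cO_{P'}}\cO_{X'}.
\end{equation}

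\emph{Case (a).} Local trivializations of the summands of $E$ give generators $f_1,\dots,f_c$ of $I$, each well defined up to a unit. By Lemma \ref{lem-envelope}, locally along $X$ we have
\[
\cO_T=\bigoplus_{m\in\mathbb N^c}(\cO_P/I^{[p]})\,f_1^{[pm_1]}\cdots f_c^{[pm_c]}.
\]
Since $(uf_i)^{[n]}=u^nf_i^{[n]}$, each summand is independent of the trivializations. So the projections to the summand $m=0$ glue to an $\cO_P$-linear map $\cO_T\to\cO_P/I^{[p]}$ sending $1$ to $1$. By \eqref{eq-bracket}, a Frobenius splitting of $P$ induces an $\cO_{X'}$-linear map $\cO_P/I^{[p]}\to\cO_{X'}$ sending $1$ to $1$. The composite is the desired retraction.

\emph{Case (b).} Let $G$ be the divided power algebra of $E^\vee$, and let $G^0\subset G$ be the graded subalgebra generated by $E^\vee$. In a local frame $y_1,\dots,y_c$ of $E^\vee$ we have $G=\cO_P\langle y\rangle$ and $G^0=\cO_P[y]/(y_1^p,\dots,y_c^p)$. The given section is a map $E^\vee\to I$. It induces algebra maps $G\to\cO_T$ and $G^0\to\cO_P/I^{[p]}$, and Lemma \ref{lem-envelope} shows that
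\begin{equation}\label{eq-OT}
\cO_T=G\otimes_{G^0}\cO_P/I^{[p]}.
\end{equation}
Put $N=(p-1)c$ and $\nu=(p-1,\dots,p-1)$. The top graded piece $G^0_N$ is a line bundle with local basis $y^{[\nu]}$. We identify it with $(\det E)^{1-p}$ by sending $y^{[\nu]}$ to $(y_1\wedge\dots\wedge y_c)^{p-1}$. This is independent of the frame, because a character of $\mathrm{GL}_c$ is determined by its restriction to the diagonal torus. The pairing $G^0\times G^0\to G^0_N$ which takes the degree $N$ part of the product is perfect.

Let $V=\Spec\Sym E$ be the total space of $E^\vee$, and put $M=\omega_P^{1-p}$. We recall the description of splittings in \cite[\S1.3]{BK}. On a smooth variety the Cartier operator defines an $\cO_{V'}$-linear map $\Tr_V:F_*\omega_V^{1-p}\to\cO_{V'}$, and Frobenius splittings correspond to global sections $u$ of $\omega_V^{1-p}$ with $\Tr_V(u)=1$. Fix such a $u$. Since $\omega_V$ is the pullback of $\omega_P\otimes\det E$, the component of $u$ of degree $N$ along the fibers is a section
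\[
u_N\in H^0\bigl(P,\Sym^NE\otimes(\det E)^{1-p}\otimes M\bigr)=\Hom(G_N,G^0_N\otimes M).
\]
Its restriction to $G^0_N$ is multiplication by a section $\sigma\in H^0(P,M)$. If $t_1,\dots,t_c$ is the frame dual to $y_1,\dots,y_c$, then $\sigma$ is the coefficient of $t^\nu$ in $u$. The coordinate formula for the Cartier operator shows that $\Tr_P(\sigma)$ is the restriction of $\Tr_V(u)$ to the zero section. Thus $\Tr_P(\sigma)=1$.

Using the perfect pairing, define $\rho:G\to G^0\otimes M$ by the condition
\[
(\rho(a)\,b)_N=u_N\bigl((ab)_N\bigr)\qquad\text{for all } b\in G^0.
\]
Then $\rho$ is $G^0$-linear and $\rho(1)=1\otimes\sigma$. By \eqref{eq-OT} it induces an $\cO_P$-linear map $\cO_T\to M/I^{[p]}M$ sending $1$ to $\sigma$. By \eqref{eq-bracket}, $\Tr_P$ induces an $\cO_{X'}$-linear map $M/I^{[p]}M\to\cO_{X'}$ sending $\sigma$ to $1$. The composite is the desired retraction.

In both cases $X$ is decomposable by Proposition \ref{prop-pd}. The last assertion of the theorem follows from (a), since projective space is Frobenius split. \qed

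\begin{ex}
Toric varieties, flag varieties and Schubert varieties are Frobenius split \cite{BK}, as are ordinary abelian varieties. So a smooth complete intersection of Cartier divisors in any of these is decomposable. When it is projective, it has degenerate Hodge--de Rham spectral sequence and satisfies Kodaira--Akizuki--Nakano vanishing. By Corollary \ref{cor-image} and Theorem \ref{thm-C}, the same then holds for every smooth projective variety obtained from it by smooth blow-downs and $K$-equivalences.
\end{ex}

\begin{ex}\label{ex-determinantal}
Let $A$ be an $m\times n$ matrix of forms of degree $a$ on $\mathbb P^\ell$, and let $U$ be the tautological subbundle on the Grassmannian $\mathrm{Gr}(r,n)$. The locus
\[
X=\{(U,x)\in\mathrm{Gr}(r,n)\times\mathbb P^\ell : A(x)U=0\}
\]
is the zero scheme of a section of $E=(U^\vee)^{\oplus m}\boxtimes\cO(a)$. It is the standard candidate for a resolution of the locus where $A$ has rank at most $n-r$.

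The total space of $U^{\oplus m}$ parametrizes subspaces $U\subset k^n$ together with a map $k^m\to U$. Taking graphs identifies it with an open subset of the Schubert variety of flags $W_1\subset W_2\subset k^n\oplus k^m$ with $\dim W_1=m$, $\dim W_2=m+r$ and $W_2\supset k^m$. Hence it is Frobenius split, and so is its product with $\mathbb A^{\ell+1}\setminus\{0\}$. This product is a $\mathbb G_m$-torsor over the total space $V$ of $E^\vee$. So $\cO_V$ is a direct summand of the pushforward of its structure sheaf, and $V$ is Frobenius split. By Theorem \ref{thm-D}(b), $X$ is decomposable whenever it is smooth of codimension $mr$.
\end{ex}

\end{document}
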